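# Deformations of Dirac operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the index is the only deformation invariant of a Fredholm $d$-tuple of Hilbert space operators. This holds for commuting tuples, and also for tuples that commute modulo the compact operators. The second assertion solves the deformation problem of Douglas and Curto. In both cases the Dirac operator defines a weak homotopy equivalence with the space of Fredholm operators, so the Atiyah–Jänich theorem holds in every dimension $d$.

For any connected open set $U\subseteq\mathbb C^d$, we also show that the commuting tuples with Taylor spectrum in $U$ form a weakly contractible space, and that the essentially commuting tuples with essential spectrum in $U$ are classified up to homotopy by the odd $K$-homology of $U$. No normality is assumed.

## Introduction

Arveson [1] showed that a commuting $d$-tuple $T=(T_1,\dots,T_d)$ carries the same information as its Dirac operator $D_T$. He used the index of $D_T$ to establish stability properties of the curvature invariant. In this paper we determine all the deformation invariants of a Fredholm Dirac operator.

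We prove that two commuting Fredholm $d$-tuples with the same index are joined by a norm continuous path of commuting Fredholm $d$-tuples. The same is true for essentially commuting tuples. More generally, families of either kind over a finite complex are classified by their index in $K$-theory (Theorem C and its corollary, in section 5). The proof rests on two results about an arbitrary connected open subset of $\mathbb C^d$. Theorem A extends Kuiper's theorem [16] to the Taylor spectrum. Theorem B is a homotopy version of the Brown–Douglas–Fillmore classification [4] for tuples that need not be essentially normal.

For $d=1$ one has the polar decomposition, and any small perturbation is allowed. For $d\geq2$ both operations destroy commutativity. One can deform the Koszul complex among all Fredholm complexes, as in Segal [19], but it then ceases to be a Koszul complex. We instead realize $T$ as the cohomology of a finite complex of multiplication tuples, and show that $T$ is homotopic to the alternating sum of the terms. In the Calkin algebra this requires that $T$ enter the complex only through terms of lower order. The obstruction to arranging this turns out to be the index class.

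The deformation problem for essentially commuting tuples was posed by Douglas [11], who solved it for essentially normal tuples. Curto studied it in [7], [8], and settled the case of essentially doubly commuting pairs with a semi-Fredholm coordinate. Li, Li and Wang [18] recently settled it for all essentially doubly commuting tuples, that is, when $[T_i,T_j^*]$ is also compact for $i\neq j$. The general case, and the corresponding problem for commuting tuples, appear to have remained open.

Several of our tools have familiar sources. The Koszul–Dolbeault complex comes from the functional calculus of Taylor [21] and Vasilescu [22], and Sobolev space models of tuples are developed by Eschmeier and Putinar [12]. The $K$-theory class of the parametrized Koszul complex was studied by Levy [17]. The continuous form of Voiculescu's theorem in section 1 is found in Dadarlat and Eilers [9], and the shortening of complexes in Lemma 2 follows Atiyah, Bott and Shapiro [3].

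## 1. Preliminaries: families of tuples and absorption

Fix $d\geq1$ and a separable infinite dimensional Hilbert space $H$, and let $\mathcal Q=\mathcal B(H)/\mathcal K(H)$. Tensor products of $C^*$-algebras are spatial. Let $c_1,\dots,c_d$ be the creation operators on $\Lambda=\Lambda\mathbb C^d$. For a $d$-tuple $T$ in a unital $C^*$-algebra $A$, put
$$
B_T=T_1\otimes c_1+\dots+T_d\otimes c_d,\qquad D_T=B_T+B_T^*,
$$
and let $D_T^+$ be the part of $D_T$ that maps even forms to odd forms.

When $T$ is commuting, $\sigma(T)$ is the compact set of $z\in\mathbb C^d$ for which $D_{z-T}$ is not invertible. In any faithful unital representation of $A$ this is the Taylor spectrum [1, §2]. It is therefore invariant under similarity, and it does not increase under unital $*$-homomorphisms. The long exact sequence of Koszul cohomology [20] gives the following fact.

**(1.1)** If $T$ is upper triangular with respect to a projection $p\in A$, with diagonal blocks $T'$ and $T''$, then each of $\sigma(T),\sigma(T'),\sigma(T'')$ lies in the union of the other two.

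In this situation, conjugating by $p+t(1-p)$ and letting $t\to0$ deforms $T$ to $T'\oplus T''$. We call this *scaling*.

Let $U\subseteq\mathbb C^d$ be nonempty, open and connected. We consider three spaces, each with the norm topology:

- $\mathcal C(U)$, the commuting tuples in $\mathcal B(H)$ with spectrum in $U$;
- $\mathcal E(U)$, the commuting tuples in $\mathcal Q$ with spectrum in $U$;
- $\mathcal F$, the commuting tuples in $\mathcal B(H)$ for which $D_T$ is Fredholm.

Let $\mathcal X$ be any one of them. When $\mathcal X=\mathcal F$ we take $U=\mathbb C^d\setminus\{0\}$, so that there is always a natural map $\mathcal C(U)\to\mathcal X$.

Throughout, $Y$ is a point or a sphere $S^k$ with $k\geq1$. A *family* is a continuous map $Y\to\mathcal X$, and $\sim$ denotes free homotopy of families. We often regard a family as one tuple in $C(Y,\mathcal B(H))$ or $C(Y,\mathcal Q)$. Its spectrum is then the union of the spectra of its values. Separable infinite dimensional Hilbert spaces are identified by unitaries, whose choice is immaterial because the unitary group is connected. Direct sum is thus associative and commutative on homotopy classes.

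Fix $a\in U$, and let $\mathbf a$ be the constant family $(a_1\mathbf 1,\dots,a_d\mathbf 1)$.

**Proposition 1.** *Every family $T$ in $\mathcal X$ satisfies $T\sim T\oplus\mathbf a$. Moreover, $gTg^{-1}\sim T$ for every continuous family $g$ of invertible elements.*

*Proof.* Let $\mathcal S\subseteq\mathcal Q$ be the separable unital $C^*$-algebra generated by the Calkin images of all $T_j(y)$, and let $\tilde{\mathcal S}$ be its preimage in $\mathcal B(H)$. Let $\rho$ be a unital representation of $\mathcal S$, of infinite multiplicity, on a separable space $L$. Then $N=\rho(T)$ is a family in $\mathcal C(U)$. We claim that
$$
T\sim T\oplus N.\tag{1.2}
$$

By Voiculescu's theorem [23] there is an isometry $v:L\oplus L\oplus\cdots\to H$ such that $bv-v(\rho(b)\oplus\rho(b)\oplus\cdots)$ is compact for all $b\in\tilde{\mathcal S}$. Its restrictions $v_n$ to the summands have orthogonal ranges, and $\|bv_n-v_n\rho(b)\|\to0$. Put
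$$
v_{n+s}=\cos(\pi s/2)\,v_n+\sin(\pi s/2)\,v_{n+1},\qquad0\leq s\leq1.
$$
Choose isometries $s_1,s_2$ commuting with $\rho$ such that $s_1s_1^*+s_2s_2^*=1$. Then
$$
u_t(\xi,\zeta)=(1-v_tv_t^*)\xi+v_ts_1v_t^*\xi+v_ts_2\zeta
$$
is a norm continuous path of unitaries $H\oplus L\to H$. As $t\to\infty$ we have $u_t^*bu_t\to b\oplus\rho(b)$, uniformly on compact subsets of $\tilde{\mathcal S}$, and likewise modulo compact operators. This proves (1.2).

For the first assertion it suffices to deform $T$ to a family having $\mathbf a$ as a direct summand, since $\mathbf a\oplus\mathbf a\cong\mathbf a$.

Suppose that $Y$ is a point. A commuting tuple of Hilbert space operators has a joint approximate eigenvalue [6]. Hence some state of $\mathcal S$ annihilates $\sum_j(T_j-\lambda_j)^*(T_j-\lambda_j)$ for some $\lambda\in\mathbb C^d$. Take for $\rho$ the infinite multiple of its GNS representation. Then $N$ acts as $\lambda$ on a subspace of infinite dimension and codimension, and $\lambda\in\sigma(N)\subseteq U$. By (1.1) and scaling, $N\sim\lambda\mathbf 1\oplus N'\sim\mathbf a\oplus N'$ in $\mathcal C(U)$.

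Suppose next that $Y$ is a sphere, with height function $x:Y\to[-1,1]$, and fix $y_0\in Y$. Choose maps $f_1,f_2:Y\to Y$, homotopic to the identity, with $f_1=y_0$ on $\{x\leq1/2\}$ and $f_2=y_0$ on $\{x\geq-1/2\}$. Then
$$
N\cong N\oplus N\sim(N\circ f_1)\oplus(N\circ f_2).
$$
Conjugate the last family by the scalar $2\times2$ rotation through a continuous angle that equals $0$ on $\{x\geq1/2\}$ and $\pi/2$ on $\{x\leq-1/2\}$. This preserves the homotopy class, and the result has the form $N'\oplus N(y_0)$. Now apply the previous case to $N(y_0)$.

Finally, $gTg^{-1}\oplus\mathbf a$ is the conjugate of $T\oplus\mathbf a$ by $g\oplus g^{-1}$, and $g\oplus g^{-1}$ is connected to the identity through invertible families. ∎

## 2. Resolutions

**Definition.** A *resolution* of a commuting tuple $T$ on $H$ consists of a graded Hilbert space $E=E^0\oplus\dots\oplus E^{2d}$, a commuting tuple $Z=\bigoplus Z^k$ on $E$, operators $\nabla$ and $h$ on $E$ of degrees $1$ and $-1$, and operators $\iota:H\to E^d$ and $\varepsilon:E^d\to H$, such that
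$$
\nabla^2=0,\qquad\nabla Z_j=Z_j\nabla,\qquad\nabla\iota=0,\tag{2.1}
$$
$$
\varepsilon\nabla=0,\qquad\varepsilon\iota=1,\qquad\nabla h+h\nabla=1-\iota\varepsilon,\qquad\varepsilon Z_j\iota=T_j.\tag{2.2}
$$
For a family in $\mathcal X$, the spaces $E^k$ are fixed, separable and infinite dimensional, and the operators are continuous functions on $Y$. When $\mathcal X=\mathcal E(U)$, all operators and equations are taken modulo compact operators.

**Lemma 1.** *Let $T,Z,\nabla,\iota$ be Hilbert space operators as above that satisfy (2.1). Suppose that $\iota$ induces a linear bijection onto $\ker\nabla/\operatorname{ran}\nabla$ which intertwines $T$ and $Z$. Then (2.2) holds for certain operators $h,\varepsilon$ that depend continuously on $\nabla,\iota$ and belong to the $C^*$-algebra generated by $\nabla$, $\iota$ and the projections onto the summands of $E\oplus H$.*

*Proof.* Give $H$ degree $d-1$ and consider $\theta=\nabla+\iota$ on $E\oplus H$. By hypothesis $\ker\theta=\operatorname{ran}\theta$. So $\Delta=\theta\theta^*+\theta^*\theta$ is invertible, and $\omega=\Delta^{-1}\theta^*$ satisfies $\theta\omega+\omega\theta=1$. The operator $\omega$ vanishes on $H$. Let $h:E\to E$ and $\varepsilon:E\to H$ be its components. The matrix entries of $\theta\omega+\omega\theta=1$ give the first three relations of (2.2). The last follows because $Z_j\iota-\iota T_j$ has range in $\operatorname{ran}\nabla$. ∎

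**Proposition 2.** *If a family $T$ in $\mathcal X$ has a resolution in which every $Z^k$ is a family in $\mathcal X$, then*
$$
T\oplus\bigoplus_{k-d\text{ odd}}Z^k\ \sim\ \bigoplus_{k-d\text{ even}}Z^k.\tag{2.3}
$$

*Proof.* We work in a faithful representation of the $C^*$-algebra of continuous functions from $Y$ to $\mathcal B(E\oplus H)$, or to the Calkin algebra of $E\oplus H$ when $\mathcal X=\mathcal E(U)$.

Since $\nabla h\nabla=\nabla$, the range of $\nabla$ is closed. Hence the algebra contains the projection $p_1$ onto $\operatorname{ran}\nabla$, the projection $p_3$ onto $\operatorname{ran}\nabla^*$, and $p_2=1_E-p_1-p_3$. These preserve degrees, and $Z^k$ is upper triangular with respect to them. Call its diagonal blocks $Z^k_{(1)},Z^k_{(2)},Z^k_{(3)}$. From (2.1) and (2.2) we obtain:

- $\nabla$ is a similarity from $Z^k_{(3)}$ to $Z^{k+1}_{(1)}$, with inverse $p_3hp_1$;
- $p_2$ vanishes except in degree $d$, and $p_2\iota$ is a similarity from $T$ to $Z^d_{(2)}$, with inverse $\varepsilon p_2$.

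The block $Z^0_{(1)}$ acts on the zero space. Induction on $k$, using (1.1), now shows that every diagonal block has spectrum in $U$. When $\mathcal X=\mathcal F$ we carry out this induction on the Calkin images, and conclude that every block has essential spectrum in $U$.

Scaling by $p_1+tp_2+t^2p_3$ therefore deforms each $Z^k$ within $\mathcal X$ to its diagonal part. After this deformation the two sides of (2.3) are similar, by the two observations above. Proposition 1 completes the proof. ∎

We also need a normal form for complexes of index zero. Let $\mathcal J$ be a closed ideal in a unital $C^*$-algebra $\mathcal A$. Let $V=V^0\oplus\dots\oplus V^d$ be a finite dimensional Hilbert space whose even and odd parts have equal dimension. Let $\delta\in\mathcal A\otimes\mathcal B(V)$ have degree $1$ and square zero, and suppose it is *exact modulo* $\mathcal J$, meaning that $\delta+\delta^*$ is invertible modulo $\mathcal J$.

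The even-to-odd part of $\delta+\delta^*$ has a class in $K_1(\mathcal A/\mathcal J)$. Its boundary in $K_0(\mathcal J)$ is the *index* of $\delta$. A differential is *elementary* if it is a direct sum of identity maps $\mathbb C^n\to\mathbb C^n$ between adjacent degrees in $[0,d]$.

**Lemma 2.** *If $\delta$ has index zero, there are elementary differentials $\delta_0,\delta_1$ and a degree preserving invertible matrix $g$ over $\mathcal A$ such that*
$$
g(\delta\oplus\delta_1)g^{-1}\equiv\delta_0\pmod{\mathcal J}.
$$
*Suppose that $\mathcal A=C(\overline\Omega,A)$ and $\mathcal J=C_0(\Omega,A)$, where $\Omega\subset\mathbb C^d$ is bounded and open. If $\delta$ is smooth near $\overline\Omega$, then $g$ can be chosen smooth near $\overline\Omega$.*

*Proof.* Adding an elementary differential does not change the index. Neither does conjugation by a degree preserving invertible matrix over $\mathcal A$: this is clear for unitaries, and follows in general by polar decomposition and homotopy invariance.

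Suppose that, modulo $\mathcal J$, the complex is the direct sum of an elementary complex and a complex $V^m\to V^{m+1}\to\dots\to V^d$ with $m\leq d-2$. Let $\alpha:V^m\to V^{m+1}$ be the corresponding block of $\delta$. By exactness $\alpha^*\alpha$ is invertible modulo $\mathcal J$, so there is a matrix $\beta$ over $\mathcal A$ with $\beta\alpha\equiv1$.

Add the elementary complex $V^m\to V^m$ in degrees $m+1,m+2$, and conjugate by the automorphism
$$
(v,w)\longmapsto\bigl(v-\alpha(w+\beta v),\ w+\beta v\bigr)
$$
of $V^{m+1}\oplus V^m$, which is a product of two unipotent matrices. Modulo $\mathcal J$, the first differential becomes $x\mapsto(0,x)$. The next one vanishes on $0\oplus V^m$, because $\delta^2=0$. So another elementary complex splits off, and the remainder begins in degree $m+1$.

We are eventually left with a single matrix $u:V^{d-1}\to V^d$. It is square, invertible modulo $\mathcal J$, and of index zero. Its class therefore comes from $K_1(\mathcal A)$. Invertibles connected to the identity lift to invertibles, so after replacing $u$ by $u\oplus1$ we find an invertible $w$ over $\mathcal A$ with $w\equiv u$. Conjugating by $w$ in degree $d-1$ gives the result.

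In the smooth case, take $\beta=\psi(\alpha^*\alpha)^{-1}\alpha^*$, where $\psi$ is a smooth cutoff equal to $1$ near $\partial\Omega$ and supported close to $\partial\Omega$. In the last step, replace $w$ by $\psi u+(1-\psi)w'$, where $w'$ is a smooth approximation to $w$. For a sufficiently thin cutoff this matrix is uniformly close to $w$, and hence invertible. ∎

## 3. Commuting tuples with spectrum in an open set

For $d=1$ and $U=\mathbb C\setminus\{0\}$, the following result says that the homotopy groups of $GL(H)$ vanish.

**Theorem A.** *For every nonempty connected open set $U\subseteq\mathbb C^d$, the space $\mathcal C(U)$ is path connected and all its homotopy groups are trivial. In particular, this holds for the space of Taylor invertible commuting $d$-tuples.*

Before giving the proof, we construct a resolution of an arbitrary commuting tuple by Sobolev spaces.

Let $\Omega$ be a nonempty bounded open set with $\overline\Omega\subset U$. Choose a smooth function $r\geq0$ on $\mathbb C^d=\mathbb R^{2d}$ with $\Omega=\{r>0\}$. Let $W^s$ be the Hilbert space of functions on $\Omega$ for which
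$$
\|u\|_s^2=\sum_{|\alpha|\leq s}\|r^{|\alpha|}\partial^\alpha u\|^2_{L^2(\Omega)}<\infty.
$$
Using all products of at most $s$ of the vector fields $r\partial_i$ gives an equivalent norm.

Put $\chi_n=\varphi(nr)$, where $\varphi$ is smooth, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. Each $r^{|\alpha|}\partial^\alpha\chi_n$ is bounded uniformly in $n$. Hence $\chi_nu\to u$ in $W^s$, and mollification shows that $C_c^\infty(\Omega)$ is dense in $W^s$.

**Lemma 3.** (i) *Let $f$ be smooth near $\overline\Omega$, with values in a $C^*$-algebra $A$. Multiplication by $f$ belongs to $A\otimes\mathcal B(W^s)$. If $f=0$ on $\partial\Omega$, then as a map from order $s+1$ to order $s$ it belongs to $A\otimes\mathcal K(W^{s+1},W^s)$.*

(ii) *For $s\geq1$, the tuple $M$ of multiplications by $z_1,\dots,z_d$ on $H\otimes W^s$ belongs to $\mathcal C(U)$, and $M\sim\mathbf a$.*

*Proof.* (i) By a cutoff and a Fourier expansion, $f$ is a limit of finite sums $\sum a_if_i$, with $a_i\in A$ and $f_i$ scalar, uniformly on $\overline\Omega$ together with all derivatives. This gives the first statement. By Rellich's theorem it also shows that $f\chi_n\in A\otimes\mathcal K(W^{s+1},W^s)$. If $f=0$ on $\partial\Omega$, then every $r^{|\alpha|}\partial^\alpha(f-f\chi_n)$ tends uniformly to zero on $\Omega$, and the second statement follows.

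(ii) If $\lambda\notin\overline\Omega$, there are smooth functions $f_j$ with $\sum f_j\cdot(z_j-\lambda_j)=1$ near $\overline\Omega$. Hence $\sigma(M)\subseteq\overline\Omega$.

Let $\mathcal P$ be the algebra of polynomials in $t_1,\dots,t_{2d}$ modulo terms of degree greater than $s$. The map
$$
u\longmapsto\sum_{|\alpha|\leq s}r^{|\alpha|}(\partial^\alpha u)\,t^\alpha/\alpha!
$$
embeds $H\otimes W^s$ isometrically in $H\otimes L^2(\Omega)\otimes\mathcal P$, for a suitable inner product on $\mathcal P$. By Leibniz's rule it intertwines $M$ with the commuting tuple $J_j=z_j+r(t_{2j-1}+it_{2j})$.

The tuple $J$ is triangular, and its diagonal entries are the normal tuple $z$ on $H\otimes L^2(\Omega)$. Shrinking the nilpotent part deforms $J$ in $\mathcal C(U)$ to a normal tuple. By the spectral theorem, a short segment joins this to a normal tuple with finite spectrum, whose eigenvalues can then be moved to $a$ inside $U$. Thus $J\sim\mathbf a$.

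By (1.1) and scaling, $J\sim M\oplus M'$ for some $M'\in\mathcal C(U)$. The countable multiple of a path in $\mathcal C(U)$ is again a path in $\mathcal C(U)$. Therefore
$$
M\sim M\oplus\mathbf a\sim M\oplus(M\oplus M')^{(\infty)}\cong(M\oplus M')^{(\infty)}\sim\mathbf a.\qquad∎
$$

Now let $A\subseteq\mathcal B(L)$ be a unital $C^*$-algebra, and let $T$ be a commuting tuple in $A$ with $\sigma(T)\subset\Omega$. Let $\delta_1$ be an elementary differential on a space $V_1$, possibly zero. Put
$$
V=\Lambda\oplus V_1,\qquad\delta(z)=B_{z-T}\oplus\delta_1.
$$

We consider $(0,q)$-forms, $0\leq q\leq d$, with values in $L\otimes V$. They are graded by the sum of $q$ and the degree in $V$. Odd operators on $L\otimes V$ act on $(0,q)$-forms with the sign $(-1)^q$. Since $\delta$ is holomorphic,
$$
\nabla=\bar\partial+\delta
$$
has square zero, and it commutes with multiplication by each $z_j$.

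Let $\mathcal W^s$ be the Hilbert space of forms
$$
u=\sum_Ir^{-|I|}u_I\,d\bar z_I,\qquad u_I\in L\otimes V\otimes W^s,\tag{3.1}
$$
normed by their coefficients $u_I$. Up to signs, $\bar\partial$ acts on the coefficients by the operators $r\bar\partial_j-|I|(\bar\partial_jr)$, and exterior multiplication by $d\bar z_j$ acts by multiplication by $r$.

Let $E^k$ be the part of $\mathcal W^{2d+1-k}$ of degree $k$. Then $\nabla:E^k\to E^{k+1}$ is bounded. We write $E=L\otimes E_0$, where $E_0$ is a finite direct sum of scalar spaces $W^s$, and we let $Z$ be multiplication by the coordinates.

**Proposition 3.** *There is a map $\iota:L\to E^d$, given by a smooth form with compact support in $\Omega$ and coefficients in $A$, such that $T,Z,\nabla,\iota$ satisfy the hypotheses of Lemma 1.*

*Proof.* We first pass to smooth forms. Let $\nabla^\dagger$ be the formal adjoint of $\nabla$ in $\mathcal W^0$, and put $P=\nabla+\nabla^\dagger$. On coefficients,
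$$
P=\sum_{i=1}^{2d}\gamma_i\,r\partial_i+b,\qquad\gamma_i^*\gamma_k+\gamma_k^*\gamma_i=\begin{cases}1/2,&i=k,\\0,&i\neq k,\end{cases}
$$
where the $\gamma_i$ are constant scalar matrices and $b$ is smooth on $\mathbb C^d$.

For smooth $u$ with compact support in $\Omega$ we have $\|\sum\gamma_i\partial_i(ru)\|^2=\frac14\sum\|\partial_i(ru)\|^2$. This gives the case $s=0$ of
$$
\|u\|_{s+1}\leq C_s(\|Pu\|_s+\|u\|_s).\tag{3.2}
$$
The general case follows by induction, since $[P,r\partial_i]$ is a combination of $1$ and the $r\partial_k$ with smooth coefficients.

Suppose that $u$ and $Pu$ belong to $\mathcal W^s$. Interior regularity for the constant coefficient elliptic operator $\sum\gamma_i\partial_i$ gives $\chi_nu\in\mathcal W^{s+1}$. By (3.2) these forms are bounded in $\mathcal W^{s+1}$, so $u\in\mathcal W^{s+1}$. It follows that $P$ is self-adjoint on the domain $\mathcal W^1$, and that $P^s$ has domain $\mathcal W^s$.

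The operator $P^2=\nabla\nabla^\dagger+\nabla^\dagger\nabla$ preserves degrees and commutes with $\nabla$ on $\mathcal W^3$. Hence continuous functions of $(1+P^2)^{-1}$ commute with $\nabla$ on $\mathcal W^1$. Put $f(x)=(1-e^{-x})/x$. The operator $\omega=\nabla^\dagger f(P^2)$ maps $\mathcal W^s$ into $\mathcal W^{s+1}$, so it maps $E^k$ into $E^{k-1}$, and
$$
1-e^{-P^2}=\nabla\omega+\omega\nabla.
$$
Thus the inclusion of $\mathcal W^\infty=\bigcap_s\mathcal W^s$ in $E$ induces an isomorphism in cohomology. The forms in $\mathcal W^\infty$ are smooth on $\Omega$.

Next we localize. Off $\sigma(T)$, the function $h_0=\delta^*(\delta\delta^*+\delta^*\delta)^{-1}$ is smooth, and
$$
\nabla h_0+h_0\nabla=1+\nu.
$$
Here $\nu$ has order zero and raises $q$, so it is nilpotent. It also commutes with $\nabla$. Hence $h_1=h_0(1+\nu)^{-1}$ satisfies $\nabla h_1+h_1\nabla=1$ off $\sigma(T)$. Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\sigma(T)$, and put
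$$
\Phi=1-\nabla(1-\chi)h_1-(1-\chi)h_1\nabla=\chi+\bar\partial\chi\wedge h_1.
$$

Consider three complexes: the smooth forms with compact support in $\Omega$, the space $\mathcal W^\infty$, and all smooth forms on $\mathbb C^d$. The operator $(1-\chi)h_1$ preserves each of them, and $\Phi$ maps each into the first. So $\Phi$ identifies their cohomology. It commutes with $Z$.

By the vector valued Dolbeault lemma, the third complex has the same cohomology as $\delta$ acting on entire $L\otimes V$-valued functions. The summand $V_1$ contributes nothing. The substitution
$$
\sum z^\alpha\xi_\alpha\longmapsto\sum(z+T)^\alpha\xi_\alpha
$$
is an automorphism of the space of entire $L$-valued functions. It fixes constants and carries $z-T$ to $z$. The Koszul complex of $z$ has cohomology only in degree $d$, where each class contains exactly one constant $\xi\otimes e$, with $e=e_1\wedge\dots\wedge e_d$. The same is therefore true for $z-T$.

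Since $(z_j-T_j)\xi\otimes e$ is a coboundary, the map $\iota\xi=\Phi(\xi\otimes e)$ has all the required properties. ∎

*Proof of Theorem A.* Let $T$ be a family in $\mathcal C(U)$, regarded as a tuple in $A=C(Y,\mathcal B(H))$. Choose $\Omega\supset\sigma(T)$ as above, and take $V_1=0$. Proposition 3 and Lemma 1 give a resolution whose operators belong to $A\otimes\mathcal B(E_0\oplus\mathbb C)$.

This algebra embeds in the continuous functions from $Y$ to the operators on $H\otimes(E_0\oplus\mathbb C)$. We thus obtain a resolution of the family $T$ in which each $Z^k$ is a finite multiple of a tuple $M$ from Lemma 3. By that lemma and Propositions 1 and 2,
$$
T\sim T\oplus\mathbf a\sim\mathbf a.
$$
So every map from a point or a sphere into $\mathcal C(U)$ is homotopic to $\mathbf a$. ∎

## 4. Essentially commuting tuples and $K$-homology

Let $T$ be a commuting tuple in a unital $C^*$-algebra $A$, with $\sigma(T)\subset\Omega\subset\overline\Omega\subset U$ and $\Omega$ bounded and open. The differential $B_{z-T}$ over $C(\overline\Omega,A)$ is exact modulo $C_0(\Omega,A)$. It therefore has an index $\kappa_\Omega(T)\in K_0(C_0(\Omega,A))$. By naturality of the boundary map, these classes are compatible as $\Omega$ increases. They define
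$$
\kappa(T)\in K_0(C_0(U,A))=\varinjlim_\Omega K_0(C_0(\Omega,A)),
$$
and $\kappa$ is additive and homotopy invariant.

For $A=C(Y,\mathcal Q)$ this group is $K^1(U\times Y)$, with compact supports, because $K_0(\mathcal Q)=0$ and $K_1(\mathcal Q)=\mathbb Z$. Put
$$
G(U,Y)=\ker\bigl(K^1(U\times Y)\to K^1(\mathbb C^d\times Y)\bigr).
$$
When $Y$ is a point this is all of $K^1(U)$, which Poincaré duality identifies with the $K$-homology group $K_1(U)$.

**Theorem B.** *Let $U\subseteq\mathbb C^d$ be nonempty, open and connected, and let $Y$ be a point or a sphere. Then $\kappa$ is a bijection from the homotopy classes of maps $Y\to\mathcal E(U)$ onto $G(U,Y)$. Every class contains a family of commuting normal tuples in $\mathcal Q$. In particular, $\pi_0(\mathcal E(U))\cong K_1(U)$.*

*Remark.* The proof of Theorem A does not pass directly to the Calkin algebra. It uses $T\otimes1$ on $H\otimes E_0$, and a nonzero compact operator does not remain compact when repeated infinitely often. The weight $r$ in (3.1) was introduced to deal with this.

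*Proof.* Put $A=C(Y,\mathcal Q)$, represented faithfully on $L$. The main point is that
$$
\kappa(T)=0\quad\Longrightarrow\quad T\sim\mathbf a.\tag{4.1}
$$

If $\kappa(T)=0$, then $\kappa_\Omega(T)=0$ for some $\Omega$. Lemma 2 gives elementary differentials $\delta_0,\delta_1$ and a smooth invertible $g$ such that $\delta=B_{z-T}\oplus\delta_1$ satisfies $g\delta g^{-1}=\delta_0$ on $\partial\Omega$.

Form the complex of Proposition 3 with this $\delta$. Multiplication by $g$ is invertible on each $E^k$ and commutes with $Z$. So the hypotheses of Lemma 1 also hold for $\iota'=g\iota$ and
$$
\nabla'=g\nabla g^{-1}=(\bar\partial+\delta_0)+(g\delta g^{-1}-\delta_0)+g\,\bar\partial(g^{-1})\wedge.\tag{4.2}
$$
The first term on the right has scalar coefficients. The second is multiplication by a smooth function vanishing on $\partial\Omega$. So is the third, since in the coordinates (3.1) it contains a factor $r$.

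Put $F=E_0\oplus\mathbb C$, and consider the $C^*$-algebra
$$
\mathcal D=A\otimes\mathcal K(F)+1\otimes\mathcal B(F)
$$
acting on $L\otimes F=E\oplus L$. The Sobolev order drops by one from $E^k$ to $E^{k+1}$, so Lemma 3(i) and (4.2) show that $\nabla'\in\mathcal D$. The tuple $Z$ and the projections onto the summands lie in $1\otimes\mathcal B(F)$. The map $\iota'$, and the tuple $T$ acting on the summand $L$, lie in $A\otimes\mathcal K(F)$. By Lemma 1, we have a resolution all of whose operators belong to $\mathcal D$.

The algebra $\mathcal D$ is a quotient of
$$
C(Y,\mathcal B(H))\otimes\mathcal K(F)+1\otimes\mathcal B(F).
$$
If an element $x+1\otimes b$ of this algebra maps to zero, then $1\otimes b\in A\otimes\mathcal K(F)$, so $b$ is compact. The kernel is therefore
$$
C(Y,\mathcal K(H))\otimes\mathcal K(F)=C(Y,\mathcal K(H\otimes F)).
$$
Hence there is a unital $*$-homomorphism from $\mathcal D$ to the continuous functions from $Y$ into the Calkin algebra of $H\otimes F$.

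This homomorphism preserves (2.1) and (2.2). It yields a resolution of the family $T$, modulo compact operators, in which each $Z^k$ is the Calkin image of a finite multiple of a tuple $M$ from Lemma 3. That lemma and Propositions 1 and 2 now give (4.1).

We turn to the range of $\kappa$. The deformation $tT$ shows that the image of $\kappa(T)$ in $K_0(C_0(\mathbb C^d,A))$ is the Bott class times $[1_A]$. Since $[1_A]=0$, we have $\kappa(T)\in G(U,Y)$.

For the converse we use two known results.

The first is Poincaré duality for $U$ [15, §4]. For compact $X\subset U$, the coordinate tuple $w$ in $C(X)$ has a class $\kappa(w)\in K_0(C_0(U)\otimes C(X))$, which is the Koszul class of the diagonal. Kasparov product with these classes gives an isomorphism
$$
\varinjlim_XKK(C(X),A)\cong K_0(C_0(U,A)).
$$
It is natural for the inclusion $U\subseteq\mathbb C^d$. Thus $G(U,Y)$ corresponds to the classes $x$ for which $x_*[1]=0$ in $K_0(A)$.

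The second is Kirchberg's existence theorem, in the form [13, Theorem A]. It implies that if $A$ is unital and properly infinite and $X$ is compact and metrizable, then every $x\in KK(C(X),A)$ with $x_*[1]=[1_A]$ is the class of a unital $*$-homomorphism $\phi:C(X)\to A$.

Our algebra $A$ is properly infinite and $[1_A]=0$. So every element of $G(U,Y)$ has the form $\phi_*\kappa(w)=\kappa(\phi(w))$, and $\phi(w)$ is a family of commuting normal tuples in $\mathcal E(U)$.

Finally, suppose that $\kappa(T)=\kappa(T')$. Choose a family $N$ with $\kappa(N)=-\kappa(T)$. By (4.1) and Proposition 1,
$$
T\sim T\oplus(N\oplus T')\cong(T\oplus N)\oplus T'\sim T'.\tag{4.3}
$$
This completes the proof. ∎

## 5. The deformation problem

Let $\mathcal F_e$ be the space of $d$-tuples in $\mathcal B(H)$ for which all $[T_i,T_j]$ are compact and $D_T$ is Fredholm. It contains $\mathcal F$, and it is the preimage of $\mathcal E(\mathbb C^d\setminus\{0\})$ under the Calkin map. That map has a continuous section, by the Bartle–Graves theorem, and its fibers are affine. Hence
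$$
\mathcal F_e\to\mathcal E(\mathbb C^d\setminus\{0\})
$$
is a homotopy equivalence.

For a family $T$ in $\mathcal F$ or $\mathcal F_e$, let $\operatorname{ind}T\in K^0(Y)$ be the index of the Fredholm family $D_T^+$.

**Theorem C.** *For every $d\geq1$, the map $T\mapsto D_T^+$ is a weak homotopy equivalence from each of $\mathcal F$ and $\mathcal F_e$ to the space of all Fredholm operators from $H\otimes\Lambda^{\mathrm{even}}$ to $H\otimes\Lambda^{\mathrm{odd}}$.*

**Corollary.** (i) *Two essentially commuting Fredholm $d$-tuples are joined by a norm continuous path of such tuples if and only if they have the same index.*

(ii) *The same is true for commuting Fredholm $d$-tuples.*

(iii) *For every finite CW complex $X$, the index gives bijections $[X,\mathcal F]\cong[X,\mathcal F_e]\cong K^0(X)$. In particular, every essentially commuting Fredholm family over $X$ can be deformed to a commuting one.*

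*Proof of Corollary.* A weak homotopy equivalence induces a bijection on homotopy classes of maps from a CW complex. So (iii) follows from Theorem C and the Atiyah–Jänich theorem [2, Appendix]. Taking $X$ to be a point gives (i) and (ii). ∎

*Proof of Theorem C.* It suffices to show that, for $Y$ a point or a sphere, the index is a bijection from homotopy classes of families onto $K^0(Y)$. Indeed, by the Atiyah–Jänich theorem, $T\mapsto D_T^+$ is then bijective on components and on free homotopy classes of spheres. Since $K^0(S^1)=\mathbb Z$, all components of the spaces concerned are simply connected, so free and based homotopy classes agree.

Let $S$ be the unilateral shift on $\ell^2$. For a Fredholm operator $F$, let $\widehat F$ be the commuting tuple on $H\otimes(\ell^2)^{\otimes(d-1)}$ whose first entry is $F$ in the first factor, and whose $j$th entry for $j\geq2$ is $S$ in the $j$th factor.

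The Dirac operator of $\widehat F$ is the graded tensor sum of $D_F$ and $d-1$ copies of $D_S$. The operator $D_S$ is invertible off its kernel, which is odd and one-dimensional. So $D_{\widehat F}$ is the direct sum of an invertible operator and a copy of $D_F$ with degree shifted by $d-1$, and the decomposition is independent of $F$. Hence
$$
\operatorname{ind}\widehat F=(-1)^{d-1}\operatorname{ind}F
$$
for families. The index is therefore surjective in both cases. By the argument of (4.3), it remains only to prove that a family of index zero is homotopic to $\mathbf a$.

*The essentially commuting case.* Regard $T$ as a tuple in $A=C(Y,\mathcal Q)$. Take $\Omega=\{\eta<|z|<R\}$, with $\eta$ small and $R$ large. We use the fact that $C(X,\mathcal B(H))$ has trivial $K$-theory for every compact $X$.

On the inner sphere, $D^+_{z-T}$ is homotopic through invertibles to $D^+_{-T}$. The class of the latter in $K_1(A)\cong K^0(Y)$ is $\operatorname{ind}T=0$. On the outer sphere, $D^+_{z-T}$ is homotopic to $D_z^+$. This also has trivial class, because it lifts to an invertible matrix function with entries in $\mathcal B(H)$. Hence $\kappa_\Omega(T)=0$, and (4.1) applies.

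*The commuting case.* Apply Lemma 2 to $B_{-T}$, with $\mathcal A=C(Y,\mathcal B(H))$ and $\mathcal J=C(Y,\mathcal K(H))$. We obtain $g$, independent of $z$, such that
$$
\delta(z):=g(B_{z-T}\oplus\delta_1)g^{-1}=\delta_0+k+z_1b_1+\dots+z_db_d
$$
on $H\otimes V$. Here $k,b_1,\dots,b_d$ are continuous operator functions on $Y$, and $k$ has compact values.

Write $V=V'\oplus V''$, where $\delta_0$ maps $V'$ unitarily onto $V''$. Choose a finite rank projection $p$ on $H$ and numbers $0<\eta<R$ such that, uniformly on $Y$,
$$
\|(1-p)k(1-p)\|+\eta\sum_j\|b_j\|<1,\qquad\|T_j\|<R.\tag{5.1}
$$

We use four Hilbert spaces of series in one variable, each having orthogonal monomials:

- $H_\eta$ and $H_R$ consist of power series, with $\|z^n\|=\eta^n$ and $\|z^n\|=R^n$ respectively;
- $L_\eta$ consists of Laurent series, with $\|z^n\|=\eta^n$ for $n\in\mathbb Z$;
- $L_{\eta,R}$ consists of Laurent series, with $\|z^n\|=R^n$ for $n\geq0$ and $\|z^n\|=\eta^n$ for $n<0$.

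Multiplication by $z$ is bounded on all four spaces, and it is invertible on the last two. Let $\Gamma$ be the complex
$$
H_\eta\oplus L_{\eta,R}\longrightarrow L_\eta,\qquad(f,f')\longmapsto f-f',
$$
in degrees $0,1$. This map is surjective and commutes with $z$. Its kernel is isomorphic to $H_R$.

Hence the tensor product complex $\Gamma^{\otimes d}$, with differential $\partial$, has cohomology $H_R^{\otimes d}$, concentrated in degree zero. Let $Z$ be its coordinate tuple, and form the total complex
$$
C=\Gamma^{\otimes d}\otimes H\otimes V,\qquad\nabla=\partial+\delta(Z),
$$
with the usual signs. Exact complexes of Hilbert spaces split, so for each $y$ the cohomology of $C$ is that of $B_{Z-T}$ on $H_R^{\otimes d}\otimes H\otimes\Lambda$.

To compute it, let $\tau$ be the backward shift $f\mapsto(f-f(0))/z$ in the first variable. Its norm on $H_R$ is $1/R$, so $\tau(Z_1-T_1)=1-\tau T_1$ is invertible. Thus $Z_1-T_1$ is injective, and its range is complementary to the functions independent of $z_1$. Repeating this for each variable, we find that the cohomology lies in degree $d$ and is represented uniquely by constants. On it, $Z$ acts as $T$. Consequently
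$$
\iota\xi=(1,1)^{\otimes d}\otimes g(\xi\otimes e_1\wedge\dots\wedge e_d)
$$
satisfies the hypotheses of Lemma 1 for each $y$.

The terms of $C$ are not all Fredholm, because $H_\eta^{\otimes d}$ occurs with infinite multiplicity. We remove all but finitely many copies. Write $C=C'\oplus C''\oplus E$, where
$$
C'=H_\eta^{\otimes d}\otimes(1-p)H\otimes V',\qquad C''=H_\eta^{\otimes d}\otimes(1-p)H\otimes V'',
$$
and $E$ is their orthogonal complement. These graded subspaces reduce $Z$ and do not depend on $y$.

By (5.1), the block $\alpha:C'\to C''$ of $\nabla$ is invertible. Therefore $C'+\nabla C'$ is an exact subcomplex, invariant under $Z$ and complementary to $E$. If $\beta:C'\to E$ is the corresponding block of $\nabla$, the projection onto $E$ along this subcomplex is
$$
\Pi(x',x'',x)=x-\beta\alpha^{-1}x''.
$$
It is continuous in $y$, preserves degrees, and commutes with $Z$. Passing to the quotient complex does not change the cohomology. So by Lemma 1, the data $Z|_E$, $\Pi\nabla|_E$ and $\Pi\iota$ extend to a resolution of the family $T$.

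Each $E^m$ is a finite direct sum of spaces of two kinds. The first kind consists of the copies of $H_\eta^{\otimes d}$ in $H_\eta^{\otimes d}\otimes pH\otimes V^m$. On each of these, $Z$ is unitarily equivalent to $\eta\widehat S$, which is homotopic to $\widehat S$ in $\mathcal F$. The even and odd parts of $V$ have equal dimension, so there are equally many such copies in even and in odd degrees, say $n$.

Every other summand has a tensor factor $L_\eta$ or $L_{\eta,R}$. One coordinate of $Z$ is invertible there, so $Z$ is Taylor invertible. By Theorem A it is homotopic to $\mathbf a$.

Propositions 1 and 2 now give
$$
T\oplus\widehat S^{\,(n)}\sim\mathbf a\oplus\widehat S^{\,(n)}\quad\text{in }\mathcal F.\tag{5.2}
$$
The operator $S\oplus S^*$ has index zero, so it is connected to $1$ through Fredholm operators. Hence
$$
\widehat S\oplus\widehat{S^*}\cong\widehat{S\oplus S^*}\sim\widehat1\sim\mathbf a.
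$$
Adding $n$ copies of $\widehat{S^*}$ to both sides of (5.2) gives $T\sim\mathbf a$. ∎

*Concluding remarks and examples.* Theorem C uses only the implication (4.1) from Theorem B. It does not depend on Poincaré duality or on Kirchberg's theorem.

A Fredholm pure $d$-contraction of finite rank satisfies $\operatorname{ind}T=(-1)^dK(T)$, where $K$ is the curvature invariant. This is [1, Theorem B] in the graded case, and is due to Gleason, Richter and Sundberg [14] in general. The corollary supplies the converse to the resulting stability of $K$: two such $d$-contractions on $H$ have the same curvature exactly when they lie in the same path component of $\mathcal F$. This applies to all infinite dimensional quotients of finite multiples of the $d$-shift by homogeneous submodules, since these are essentially normal by [5], [10], and hence Fredholm.

The comparison of homology and cohomology in [1, §2] gives $\operatorname{ind}T^*=(-1)^d\operatorname{ind}T$. So when $d$ is even, every commuting Fredholm $d$-tuple can be deformed to its adjoint through commuting Fredholm $d$-tuples. For instance, the $2$-shift, the coordinate pair on the Hardy space of the bidisc, and their adjoints all lie in one path component of $\mathcal F$.

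Finally, the agreement of the commuting and essentially commuting theories does not extend from $\mathbb C^d\setminus\{0\}$ to every open set. Take
$$
U=\{z\in\mathbb C^2:|z_1z_2-1|<1/2\}.
$$
If a pair has essential spectrum in $U$, then $T_1$ is Fredholm, so $\operatorname{ind}T_1$ is a deformation invariant. It equals $-1$ for the essentially commuting pair $(S,S^*)$.

Now suppose that $T_1$ and $T_2$ commute. The point $0$ lies in the unbounded component of the complement of the essential spectrum of $T_1T_2$. It is therefore at worst an isolated point of $\sigma(T_1T_2)$, with a Riesz idempotent of finite rank. The operator $T_1$ commutes with this idempotent and is invertible on its kernel, so $\operatorname{ind}T_1=0$. Thus $(S,S^*)$ cannot be deformed to a commuting pair while its essential spectrum stays in $U$.

## References

1. W. Arveson, *The Dirac operator of a commuting d-tuple*, J. Funct. Anal. 189 (2002), 53–79.
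2. M. F. Atiyah, *K-theory*, Benjamin, 1967.
3. M. F. Atiyah, R. Bott and A. Shapiro, *Clifford modules*, Topology 3, suppl. 1 (1964), 3–38.
4. L. G. Brown, R. G. Douglas and P. A. Fillmore, *Extensions of C\*-algebras and K-homology*, Ann. of Math. 105 (1977), 265–324.
5. C. Bruce and A. Dor-On, *A proof of the Arveson–Douglas conjecture*, arXiv:2611.37464.
6. J. Bunce, *The joint spectrum of commuting nonnormal operators*, Proc. Amer. Math. Soc. 29 (1971), 499–505.
7. R. E. Curto, *On the connectedness of invertible n-tuples*, Indiana Univ. Math. J. 29 (1980), 393–406.
8. R. E. Curto, *Fredholm and invertible n-tuples of operators. The deformation problem*, Trans. Amer. Math. Soc. 266 (1981), 129–159.
9. M. Dadarlat and S. Eilers, *Asymptotic unitary equivalence in KK-theory*, K-Theory 23 (2001), 305–322.
10. L. Ding, X. Fang and X. Tang, *The homogeneous Arveson–Douglas theorem*, arXiv:2611.41335.
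11. R. G. Douglas, *The relation of Ext to K-theory*, Symposia Mathematica XX, Academic Press, 1976.
12. J. Eschmeier and M. Putinar, *Spectral decompositions and analytic sheaves*, Oxford University Press, 1996.
13. J. Gabe, *Classification of $\mathcal O_\infty$-stable C\*-algebras*, Mem. Amer. Math. Soc. 293 (2024); arXiv:1910.06504.
14. J. Gleason, S. Richter and C. Sundberg, *On the index of invariant subspaces in spaces of analytic functions of several complex variables*, J. Reine Angew. Math. 587 (2005), 49–76.
15. G. G. Kasparov, *Equivariant KK-theory and the Novikov conjecture*, Invent. Math. 91 (1988), 147–201.
16. N. H. Kuiper, *The homotopy type of the unitary group of Hilbert space*, Topology 3 (1965), 19–30.
17. R. N. Levy, *Algebraic and topological K-functors of commuting n-tuple of operators*, J. Operator Theory 21 (1989), 219–253.
18. C. Li, G. Li and K. Wang, *Path components of almost doubly commuting Fredholm tuples*, arXiv:2611.15994.
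19. G. Segal, *Fredholm complexes*, Quart. J. Math. Oxford 21 (1970), 385–402.
20. J. L. Taylor, *A joint spectrum for several commuting operators*, J. Funct. Anal. 6 (1970), 172–191.
21. J. L. Taylor, *The analytic-functional calculus for several commuting operators*, Acta Math. 125 (1970), 1–38.
22. F.-H. Vasilescu, *A Martinelli type formula for the analytic functional calculus*, Rev. Roumaine Math. Pures Appl. 23 (1978), 1587–1605.
23. D. Voiculescu, *A non-commutative Weyl–von Neumann theorem*, Rev. Roumaine Math. Pures Appl. 21 (1976), 97–113.
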